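\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sq}{\operatorname{sq}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}

\numberwithin{equation}{section}
\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}
 \newtheorem{ex}[thm]{Example}

\begin{document}

\title[Zero-cycles on cubics and parametrizations of odd degree]
{Zero-cycles on cubic hypersurfaces and unirational parametrizations of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
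\keywords{Cubic hypersurfaces, unirationality, decomposition of the diagonal}
\subjclass[2020]{Primary 14E08; Secondary 14C25, 14J70, 14M20}

\begin{abstract}
For a smooth complex cubic hypersurface of any dimension $n \geq 3$, we prove that
a unirational parametrization of odd degree exists if and only if
the Chow group of zero-cycles is universally trivial.
\end{abstract}

\maketitle

\section{Introduction}

Let $X \subset \PP^{n+1}$ be a smooth complex cubic hypersurface of dimension $n \geq 3$.
A unirational parametrization of $X$ is a dominant rational map $\PP^n \dashrightarrow X$.
There is always one of degree 2 \cite[App. B]{CG}, and
it is a well-known problem to decide which cubics also have one of odd degree.
A parametrization of degree $m$ implies that $m$ kills the degree 0 part of $\CH_0(X_L)$
for every field $L \supset \CC$.
So a necessary condition is that $\CH_0(X)$ is \emph{universally trivial}, that is,
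$\deg:\CH_0(X_L) \to \ZZ$ is an isomorphism for all $L$.
Voisin \cite{V} and Colliot-Th\'el\`ene \cite{CT} found many cubics with this property.
It fails for a very general cubic threefold, by
Engel, de Gaay Fortman and Schreieder \cite{EGS}.

Parametrizations of odd degree have been constructed for particular classes of cubics.
For $n=4$, Hassett and Tschinkel \cite{HT} used secant lines of rational surfaces in $X$.
This method applies to a general special cubic fourfold of discriminant
$d=14,18,26,30,38$ (see \cite[sect. 4]{H}) and $d=42$ (Lai \cite{L}).
The recent preprint \cite{Odd} treats all special cubic fourfolds with $d \equiv 2 \bmod 4$.
For $n=3$, Yang, Yu and Zhu \cite{YYZ} found a 2-dimensional family of cubics with a
parametrization of degree 3, and they deduced examples in all higher odd dimensions.
They asked whether other cubic threefolds have parametrizations of coprime degrees,
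and whether this property is preserved by smooth specialization.
In this paper, we show that the above necessary condition is sufficient in every dimension.

\begin{thm}[{Theorem \ref{thm:main}}]\label{thm:main0}
Let $X$ be a smooth complex cubic hypersurface of dimension $n \geq 3$.
Then $X$ has a unirational parametrization of odd degree if and only if
$\CH_0(X)$ is universally trivial.
\end{thm}

\begin{rem}
\begin{enumerate}
\item[(1)]
Combined with \cite{V}, the theorem says that a cubic threefold has a parametrization of odd degree
exactly when the minimal class $\theta^4/4!$ of its intermediate Jacobian is algebraic.
This gives families of dimension at least 7 (Corollary \ref{cor:threefold}), and answers
the first question of \cite{YYZ} quoted above.
For cubics, the second one is answered by Corollary \ref{cor:special}.
\item[(2)]
We obtain no bound on the degree, and we make no claim on stable or retract rationality.
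\end{enumerate}
\end{rem}

For the proof, we study the points of $X$, over all extension fields of $\CC$,
which lift to some rational variety.
We show that points on lines have this property.
If $\CH_0(X)$ is universally trivial, it follows that the diagonal of $X$ is,
modulo 2 and up to one term, a cycle coming from rational varieties.
We take the symmetric square of this relation over the first factor, and
send a pair of points to the third point on their secant line.
The result is a cover of $X$ of odd degree which lifts to a rational variety.

Several ideas come from earlier work.
The description of the Hilbert square by the third point is due to
Galkin and Shinder \cite{GS}, and Voisin \cite{V} applied it to the diagonal.
Proposition \ref{prop:generation} is a variant modulo 2 of results of Shen \cite{S} and Mboro \cite{Mb}
on the generation of cycles by lines.
The symmetric square of a cycle is the operation which underlies the
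Steenrod operations on Chow groups \cite{Br}.

The paper is arranged as follows.
In section \ref{sect:lift}, we introduce liftable points, reduce the problem
to lifting the generic point over an extension of odd degree (Proposition \ref{prop:cut}),
and collect the facts on lines which we need.
Section \ref{sect:cycles} contains the proof of the theorem.
We rewrite the diagonal in subsection \ref{subsect:generation},
define a parity invariant in subsection \ref{subsect:parity},
and compute it in two ways in subsection \ref{subsect:square}.
Applications are given in section \ref{sect:example}.

\smallskip
{\it Notation.}
\begin{enumerate}
\item
A variety is an integral quasi-projective scheme, over $\CC$ unless otherwise stated.
We set $\Ch_k(Y):=\CH_k(Y)/2$. For intersection theory, we follow \cite{F}.
\item
$F$ is the equation of $X$. We write $F(a,b,c)$ for the symmetric trilinear form with
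$F(a,a,a)=F(a)$. The hyperplane class is denoted by $h$, and
the diagonal by $\Delta \subset X \times X$.
\item
We set $K:=\CC(X)$, and $\eta \in X(K)$ is the generic point.
We fix a point $o \in X(\CC)$.
\item
$\mathcal F$ is the Fano scheme of lines in $X$. It is smooth of pure dimension $2n-4$ \cite{AK}.
Let $P \to \mathcal F$ be the universal line and $q:P \to X$ the evaluation map.
\end{enumerate}

\section{Liftable points and lines.}\label{sect:lift}

\subsection{Liftable points}

In this subsection, $Y$ is an arbitrary projective variety of dimension $n \geq 1$.

\begin{defn}
Let $L \supset \CC$ be a field.
A point $y \in Y(L)$ is \emph{liftable} if there are a smooth rational variety $W$ over $\CC$
of any dimension, a morphism $f:W \to Y$ and a point $w \in W(L)$ with $f(w)=y$.
\end{defn}

By resolving a compactification of the graph of $f$, we can always take $W$ to be projective.

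Part (1) of the next lemma is the theorem of Gromov \cite{G} and Bogomolov--B\"ohning \cite{BB}
on uniform rationality of blow-ups, stated for several points at once.

\begin{lem}\label{lem:Pic}
Let $W$ be obtained from $\PP^m$ $(m \geq 2)$ by successive blow-ups along
smooth connected centers of codimension at least $2$.
Let $S \subset W(\CC)$ be a finite set.
\begin{enumerate}
\item[(1)]
$S$ has an open neighborhood which is isomorphic to an open subset of $\Af^m$.
\item[(2)]
$\Pic(W)$ is generated by prime divisors which are rational and disjoint from $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims are clear for $\PP^m$. Assume that they hold for $W$ and all finite subsets.
Let $\pi:W' \to W$ be the blow-up along $C$, where $d:=\dim C \leq m-2$, and let
$C'$ be the exceptional divisor.
Take a finite set $S' \subset W'(\CC)$.
After enlarging it, we may assume that $S:=\pi(S')$ meets $C$.

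(1)
Let $V \subset \Af^m$ be a neighborhood of $S$, and $\overline{C}$ the closure of $C \cap V$ in $\Af^m$.
We take general linear coordinates
$(x,y)=(x_0,\dots,x_d,y_1,\dots,y_{m-d-1})$.
The kernel of $x:\Af^m \to \Af^{d+1}$ defines a general linear subspace of codimension $d+1$
in the space $\PP^{m-1}$ of directions.
Hence it misses the following sets, all of dimension at most $d$:
\begin{itemize}
\item the points at infinity of $\overline{C}$;
\item the directions of lines joining a point of $S$ to another point of $\overline{C}$;
\item $\PP(T_s C+\CC \nu)$, for each point of $S' \cap C'$ given by a normal direction $\nu$ at $s \in C$.
\end{itemize}
Therefore $x|_{\overline{C}}$ is finite, and for $s \in S$ its scheme-theoretic fiber over $x(s)$
is the reduced point $s$ if $s \in C$, and is empty otherwise.
By Nakayama's lemma, $x|_{\overline{C}}$ is a closed immersion over an affine neighborhood $V_0$ of $x(S)$.
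So over $V_0$, the ideal of $\overline{C}$ is generated by a polynomial $g(x)$ and
functions $y_i-a_i(x)$ with $a_i \in \mathcal O(V_0)$.
We shrink $V$ and replace $y_i$ by $y_i-a_i(x)$.
Then the ideal of $C \cap V$ is $(g,y_1,\dots,y_{m-d-1})$.

By the choice of $x$, we have $g(x(s)) \ne 0$ for $s \in S \setminus C$, and
$dg(\nu) \ne 0$ for the above directions $\nu$.
Thus $S'$ lies in the open subset of $\pi^{-1}(V)$ on which $g$ generates the ideal of $C'$.
With $z_i:=y_i/g$, this subset is
$$
V'=\{(x,z) \in \Af^m \mid (x,g(x)z) \in V \}.
$$

(2)
Choose $\tau \in \CC$ which is not a value of $z_1$ on $S'$.
The closure $D' \subset W'$ of $\{z_1=\tau\} \subset V'$ is a rational prime divisor disjoint from $S'$.
It is the strict transform of the closure $D \subset W$ of $\{y_1=\tau g(x)\} \subset V$,
which has multiplicity 1 along $C$. Hence $D'=\pi^*D-C'$.
By assumption, $\Pic(W)$ is generated by rational prime divisors disjoint from $S$.
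They do not contain $C$, so their pull-backs are rational prime divisors disjoint from $S'$.
Together with $D'$, these generate $\Pic(W')=\pi^*\Pic(W) \oplus \ZZ C'$.
\end{proof}

\begin{prop}\label{prop:cut}
Let $p$ be a prime number.
Assume that the generic point of $Y$ becomes liftable over a finite extension of $\CC(Y)$
of degree prime to $p$.
Then there is a dominant rational map $\PP^n \dashrightarrow Y$ of degree prime to $p$.
\end{prop}

\begin{proof}
We have a dominant morphism $f:W \to Y$ from a smooth rational variety, whose generic fiber
has a closed point of degree prime to $p$.
This fiber is smooth and integral over $\CC(Y)$.
The greatest common divisor of the degrees of closed points of such a variety does not change
when we pass to a dense open subset \cite[Prop. 6.8]{GLL}.
So we may assume that $W$ is open in $\Af^m$, and that it contains an $n$-dimensional closed subvariety $Z$
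which dominates $Y$ with degree prime to $p$.
If $m=n$, we are done.

Assume that $m \geq n+2$. For general linear coordinates $x_1,\dots,x_m$,
the projection to the first $m-1$ coordinates is birational on $Z$.
Hence $x_m=a/b$ on $Z$, where $a,b \in \CC[x_1,\dots,x_{m-1}]$ and $b|_Z \ne 0$.
The subvariety $\{b \ne 0,\ x_m=a/b\}$ of $W$ is isomorphic to an open subset of $\Af^{m-1}$
and contains the generic point of $Z$.
Repeating this, we reduce to the case $m=n+1$.

By Hironaka's theorem, $f:\PP^{n+1} \dashrightarrow Y$ becomes a morphism $f':W' \to Y$
after blow-ups as in Lemma \ref{lem:Pic}.
The homomorphism $f'_*:\Pic(W') \to \CH_n(Y)=\ZZ$ takes a value prime to $p$
on the strict transform of $Z$.
By Lemma \ref{lem:Pic} (2), it also takes such a value on a rational prime divisor.
\end{proof}

\begin{rem}
The assumption of Proposition \ref{prop:cut} is a form of
$p$-retract rationality in the sense of Merkurjev \cite{Me}.
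\end{rem}

\subsection{Points on lines}\label{subsect:lines}

We return to the cubic $X$. For $y \in X(\CC)$, let $H_y$ be the tangent hyperplane at $y$,
and set $X_y:=X \cap H_y$.
For a general $y$, the only singularity of $X_y$ is an ordinary double point at $y$.
By Bertini's theorem, the same is true for a general linear section of $X_y$ through $y$
of positive dimension.
These cubics are integral, and the projection from $y$ shows that they are rational.
Thus we get the following.

\begin{lem}\label{lem:h}
For $1 \leq k \leq n-1$, $h^{n-k} \in \CH_k(X)$ is the class of a rational subvariety.
\end{lem}

\begin{lem}\label{lem:line}
Let $L \supset \CC$ be a field and $\ell \subset X_L$ a line defined over $L$.
Then every point of $\ell(L)$ is liftable.
\end{lem}

\begin{proof}
For $z \in \PP^{n+1}(L)$, the condition $z \in H_y$ is a non-zero quadratic equation for $y$,
so it defines a proper closed subset of $X_L$.
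Since $X(\CC)$ is dense in $X_L$, we can choose general points $y,y' \in X(\CC)$, not on $\ell$,
such that $\ell \cap H_y$ is a single point $a_0$ and $a_0 \notin H_{y'}$.
We set $b_0:=\ell \cap H_{y'}$.
Then $(a_0,b_0)$ is an $L$-point of
$$
S:=\bigl(X_y \setminus (H_{y'} \cup \{y\})\bigr) \times \bigl(X_{y'} \setminus (H_y \cup \{y'\})\bigr),
$$
which is a smooth rational variety of dimension $2n-2$.

By sending $(a,b)$ to the line through $a$ and $b$, we identify
$(H_y \setminus H_{y'}) \times (H_{y'} \setminus H_y)$ with an open subset of the Grassmannian of lines.
On $S$, we have
$$
F(sa+tb)=3st\bigl(sF(a,a,b)+tF(a,b,b)\bigr).
$$
So the subscheme $S_0 \subset S$ defined by $F(a,a,b)=F(a,b,b)=0$ is
an open subscheme of $\mathcal F$. In particular it is smooth of codimension 2 in $S$.
In the universal line over $S$, consider
$$
W:=\{(a,b,[sa+tb]) \mid sF(a,a,b)+tF(a,b,b)=0 \}.
$$
This is the blow-up of $S$ along $S_0$, and hence it is smooth and rational.
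The last entry defines a morphism $W \to X$, which maps the fiber over $(a_0,b_0) \in S_0(L)$
isomorphically onto $\ell$.
\end{proof}

\subsection{Secant lines}\label{subsect:secant}

Let $B$ be the blow-up of $X \times X$ along $\Delta$, with projections $p_1,p_2:B \to X$ and
exceptional divisor $E=\PP(T_X)$.
Let $r:B \to X^{[2]}$ be the map to the Hilbert scheme of two points.
It is a flat double cover, which is \'etale outside $E$ and maps $E$ isomorphically onto $r(E)$.

Each $\xi \in X^{[2]}$ spans a line $\ell_\xi$.
Let $M \subset X^{[2]}$ be the open subset where $\ell_\xi \not\subset X$.
We define
$$
\rho:M \to X \quad \text{by} \quad \ell_\xi \cap X=\xi+\rho(\xi).
$$
As observed in \cite{GS}, the map $\xi \mapsto (\rho(\xi),\ell_\xi)$ is an open immersion
\begin{equation}\label{eq:bundle}
M \hookrightarrow \{(x,\ell) \mid x \in X,\ \text{$\ell \subset \PP^{n+1}$ is a line through $x$} \}
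\end{equation}
into a $\PP^n$-bundle over $X$.
Its image is given by $\ell \not\subset X$, and the inverse is $(x,\ell) \mapsto (\ell \cap X)-x$.
The Pl\"ucker class $\sigma$ is a relative hyperplane class of this bundle.

We set $U:=r^{-1}(M)$, $p_3:=\rho \circ r:U \to X$ and $h_i:=p_i^*h$.

\begin{lem}\label{lem:relation}
In $\Pic(U)$, we have $\sigma=h_1+h_2-E$ and $h_3=2h_1+2h_2-3E$.
In particular
\begin{equation}\label{eq:E=h}
E \equiv h_3 \mod 2.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal S$ be the pull-back of the tautological bundle of rank 2, so that $c_1(\mathcal S)=-\sigma$.
The determinant of $\mathcal O(-h_1) \oplus \mathcal O(-h_2) \to \mathcal S$
vanishes exactly on $E$, with multiplicity 1. This is the first relation.
For $i=1,2,3$, the quotient map $\mathcal S \to \mathcal S/\mathcal O(-h_i)$ is a section of
$\mathcal S^\vee(h_i-\sigma)$.
The product of these sections and the section $F|_{\mathcal S}$ of $\Sym^3 \mathcal S^\vee$
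are nowhere zero, and they define the same divisor on each line.
Hence $h_1+h_2+h_3=3\sigma$, which gives the second relation.
\end{proof}

\section{Cycles modulo 2 and parametrizations}\label{sect:cycles}

\subsection{Generation of cycles.}\label{subsect:generation}

\begin{prop}[{cf. \cite{S}, \cite{Mb}}]\label{prop:generation}
Let $L \supset \CC$ be a field and $1 \leq k \leq n-1$.
Then $\Ch_k(X_L)$ is generated by $h^{n-k}$ and $q_* \Ch_k(P_L)$.
\end{prop}

\begin{proof}
All schemes in this proof are taken over $L$.
Let $Z \subset X_L$ be an integral closed subscheme of dimension $k$.
It is generically smooth over $L$.
Let $\widetilde{Z} \subset B_L$ be the blow-up of $Z \times_L Z$ along its diagonal.
The cycle $[\widetilde{Z}]$ is invariant under the covering involution and has no component in $E$.
Hence $[\widetilde{Z}]=r^*\zeta$ for a cycle $\zeta$ on $X^{[2]}_L$. Moreover
\begin{equation}\label{eq:Segre}
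p_{1*}\bigl(E^k \cdot [\widetilde{Z}]\bigr)=(-1)^{k-1}[Z].
\end{equation}
Indeed the left hand side is a $k$-cycle supported on $Z$, and its coefficient can be computed
over the smooth locus of $Z$, where $E \cap \widetilde{Z}=\PP(T_Z)$.

By \eqref{eq:bundle} and the projective bundle formula, we can write
$\zeta|_{M_L}=\sum_i \rho^*(\alpha_i)\sigma^i$ with $\alpha_i \in \CH_*(X_L)$.
Then \eqref{eq:E=h} gives
$$
E \cdot [\widetilde{Z}]=\sum_i p_3^*(h \alpha_i)\sigma^i \quad \text{in } \Ch_*(U_L).
$$
If $\iota:X_L \to \PP^{n+1}_L$ is the inclusion, then $3h\alpha_i=\iota^*\iota_*\alpha_i$
is an integral multiple of a power of $h$.
So the right hand side is a polynomial in $h_3$ and $\sigma$, and
by Lemma \ref{lem:relation} it is a polynomial $\Phi(h_1,h_2,E)$.
By the localization sequence,
$$
E \cdot [\widetilde{Z}]=\Phi(h_1,h_2,E)+\beta \quad \text{in } \Ch_*(B_L),
$$
where $\beta$ is supported on $(B \setminus U)_L$.

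We multiply this by $E^{k-1}$ and apply $p_{1*}$. By \eqref{eq:Segre}, the left hand side becomes $[Z]$.
A monomial in $h_1,h_2,E$ is sent to an integral multiple of a power of $h$,
since the Segre classes of $T_X$ are of this form.
Finally, the restriction of $p_1$ to $B \setminus U$ factors as
$$
B \setminus U \to P \xrightarrow{\ q\ } X, \qquad b \mapsto (\ell_{r(b)},p_1(b)) \mapsto p_1(b).
$$
Hence $p_{1*}(E^{k-1} \cdot \beta) \in q_*\Ch_k(P_L)$.
\end{proof}

\begin{defn}
Let $R \subset \Ch_n(X \times X)$ be the sum of the images of
$$
(1 \times f)_*:\Ch_n(X \times W) \to \Ch_n(X \times X),
$$
where $f:W \to X$ runs over all morphisms from smooth projective rational varieties.
\end{defn}

\begin{rem}\label{rem:R}
Let $Z$ be a projective variety of dimension $n$ and $(u,v):Z \to X \times X$ a morphism.
If $v$, regarded as a point of $X(\CC(Z))$, is liftable, then $(u,v)_*[Z] \in R$.
Indeed $v$ factors through a rational map $Z \dashrightarrow W$, and we may replace $Z$ by
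the closure of its graph.
\end{rem}

\begin{prop}\label{prop:diagonal}
Assume that $\eta=o$ in $\Ch_0(X_K)$.
Then $\Delta+\epsilon\,[o \times X] \in R$ for some $\epsilon \in \{0,1\}$.
\end{prop}

\begin{proof}
Let $N^k \subset \Ch_n(X \times X)$ be generated by the subvarieties whose image
under the first projection has codimension at least $k$.
By our assumption and the localization sequence, $\Delta-[X \times o] \in N^1$.
Clearly $[X \times o] \in R$.
Since $\CH_0(X)=\ZZ$, the group $N^n$ is generated by $[o \times X]$.
So it is enough to show that
$$
N^k \subset R+N^{k+1} \quad (1 \leq k \leq n-1).
$$

Let $\Gamma \subset X \times X$ be an $n$-dimensional subvariety whose first projection $T$
has codimension $k$, and set $L:=\CC(T)$.
The generic fiber of $\Gamma \to T$ is a $k$-cycle on $X_L$.
We apply Proposition \ref{prop:generation} to it and spread the relation out
over a dense open subset of $T$. We get
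$$
[\Gamma] \equiv a\,[T \times Y]+\sum_j (1 \times q)_*[Z_j] \mod N^{k+1},
$$
where $a \in \ZZ/2$, $Y \subset X$ is the rational subvariety of Lemma \ref{lem:h}, and
$Z_j \subset T \times P$ are subvarieties of dimension $n$.
The first term lies in $R$.
The point of $X(\CC(Z_j))$ defined by $Z_j \to P \to X$ lies on a line defined over $\CC(Z_j)$.
So the other terms lie in $R$ by Lemma \ref{lem:line} and Remark \ref{rem:R}.
\end{proof}

\subsection{A parity invariant.}\label{subsect:parity}

We shall derive a contradiction from the following assumption.
\begin{equation}\label{eq:assume}
\text{$\eta$ is not liftable over any extension of $K$ of odd degree.} \tag{$*$}
\end{equation}

Let $\Omega:=X^{[2]} \setminus r(E)$ be the variety of unordered pairs of distinct points.
Let $\lambda \in \Pic(\Omega)$ be the anti-invariant part of $r_*\mathcal O$ for
the \'etale double cover $r:(X \times X) \setminus \Delta \to \Omega$.
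We denote by $M_\eta$ and $U_\eta$ the generic fibers of $\rho$ and $p_3$, and by
$\Omega_\eta \subset M_\eta$ the generic fiber of $\rho:\Omega \cap M \to X$.
By \eqref{eq:bundle}, we have open immersions
$$
\Omega_\eta \subset M_\eta \subset \PP^n_K,
$$
where $\PP^n_K$ is the space of lines through $\eta$.

\begin{lem}\label{lem:even}
Under \eqref{eq:assume}, every closed point of $\PP^n_K \setminus \Omega_\eta$ has even degree over $K$.
\end{lem}

\begin{proof}
A closed point of $\PP^n_K \setminus M_\eta$ is a line in $X$ through $\eta$,
defined over its residue field. So it has even degree by Lemma \ref{lem:line}.
It follows that the degree modulo 2 is well-defined on $\Ch_0(M_\eta)$.

Let $z$ be a closed point of $M_\eta \setminus \Omega_\eta$.
It is the image of a closed point $z'$ of $U_\eta$ which lies on $E$ and has the same residue field.
The closure $Z \subset E$ of $z'$ is a complex variety of dimension $n$.
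Since $p_1:E \to X$ is a projective bundle with tautological line bundle $\mathcal O(E)|_E$,
the restriction $\CH^*(B) \to \CH^*(E)$ is surjective.
Hence $[Z]=E \cdot \beta$ in $\CH_n(B)$ for some class $\beta$.
We restrict this to $U_\eta$. Since $h_3$ is trivial on $U_\eta$,
\eqref{eq:E=h} shows that $[z']=0$ in $\Ch_0(U_\eta)$.
Pushing forward by the finite map $U_\eta \to M_\eta$, we get $[z]=0$ in $\Ch_0(M_\eta)$.
Therefore $z$ has even degree.
\end{proof}

By Lemma \ref{lem:even}, under \eqref{eq:assume} we have a homomorphism
\begin{equation}\label{eq:phi}
\varphi:\Ch_n(\Omega) \to \Ch_0(\Omega_\eta) \xrightarrow{\ \deg\ } \ZZ/2.
\end{equation}
For a subvariety $Z \subset \Omega$ of dimension $n$, $\varphi([Z])$ is the degree of
$\rho:Z \cap M \to X$ modulo 2, where the degree of a non-dominant map is 0.
We set
$$
X^o:=\{ \{o,x\} \mid x \in X \setminus \{o\} \} \subset \Omega.
$$

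\begin{lem}\label{lem:values}
Under \eqref{eq:assume}, we have $\varphi([X^o])=1$ and $\varphi(c_1(\lambda)^n)=0$.
\end{lem}

\begin{proof}
On $X^o$, $\rho$ is the covering involution of the projection $X \dashrightarrow \PP^n$ from $o$.
So it has degree 1.

Take coordinates over $K$ with $\eta=(1:0:\dots:0)$, and write
$F=x_0^2F_1+x_0F_2+F_3$, where $F_i$ is a form of degree $i$ in $x_1,\dots,x_{n+1}$.
The pair corresponding to a point of $\Omega_\eta$ is the zero locus of the binary form
$s^2F_1+stF_2+t^2F_3$.
Hence the double cover of $\Omega_\eta$ is obtained by taking a square root,
in $\mathcal O_{\PP^n_K}(2)$, of the discriminant $F_2^2-4F_1F_3$.
Thus $\lambda|_{\Omega_\eta} \cong \mathcal O(-2)$, and its first Chern class is divisible by 2.
\end{proof}

\subsection{The square of a correspondence.}\label{subsect:square}

We set
$$
\widehat{Q}:=\{((t,x),(t',x')) \in (X \times X)^2 \mid x \ne x' \}.
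$$
The exchange of the two factors acts freely on $\widehat{Q}$. Let $\nu:\widehat{Q} \to Q$ be the quotient.
Then $\nu^*$ is a bijection from the cycles on $Q$ to the invariant cycles on $\widehat{Q}$.
The locus $t=t'$ descends to a regular embedding
$$
j:X \times \Omega \to Q
$$
of codimension $n$. The involution acts by $-1$ on the normal directions of this locus, so
the normal bundle of $j$ is $T_X \boxtimes \lambda$.
Let $\pi:X \times \Omega \to \Omega$ be the projection.

\begin{defn}
For an $n$-cycle $\Gamma$ on $X \times X$, let $\Gamma^{(2)}$ be the $2n$-cycle on $Q$ such that
$\nu^*\Gamma^{(2)}=(\Gamma \times \Gamma)|_{\widehat{Q}}$. We set
$$
\sq(\Gamma):=\pi_* j^* \Gamma^{(2)} \in \Ch_n(\Omega).
$$
\end{defn}

\begin{lem}\label{lem:sq}
$\sq(\Gamma)$ depends only on the class of $\Gamma$ in $\Ch_n(X \times X)$.
\end{lem}

\begin{proof}
If we add twice a cycle to $\Gamma$, then the coefficients of $\Gamma \times \Gamma$, and hence
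those of $\Gamma^{(2)}$, do not change modulo 2.

Assume that $\Gamma_0$ and $\Gamma_\infty$ are rationally equivalent.
There is a cycle $\sum_i a_i[G_i]$ on $X \times X \times \PP^1$, with $G_i$ integral and flat over $\PP^1$,
whose fibers over $0$ and $\infty$ differ by $\Gamma_0-\Gamma_\infty$ \cite[Prop. 1.6]{F}.
After adding a constant family, we may assume that these fibers are $\Gamma_0$ and $\Gamma_\infty$.
The schemes $G_i \times_{\PP^1} G_{i'}$ are flat over $\PP^1$. So the invariant cycle
$$
\sum_{i,i'} a_i a_{i'}[G_i \times_{\PP^1} G_{i'}]
$$
has the fibers $\Gamma_0 \times \Gamma_0$ and $\Gamma_\infty \times \Gamma_\infty$ \cite[Lem. 1.7.2]{F}.
Its restriction to $\widehat{Q} \times \PP^1$ descends to $Q \times \PP^1$ and gives
a rational equivalence between $\Gamma_0^{(2)}$ and $\Gamma_\infty^{(2)}$.
\end{proof}

\begin{lem}\label{lem:sq-diagonal}
$\sq(\Delta+[o \times X])=[X^o]+c_1(\lambda)^n$.
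\end{lem}

\begin{proof}
We set $e:=[o \times X]$. Then
$$
(\Delta+e)^{(2)}=\Delta^{(2)}+\nu_*\bigl((\Delta \times e)|_{\widehat{Q}}\bigr)+e^{(2)}.
$$
On $(\Delta \times \Delta) \cap \widehat{Q}$, we have $t=x \ne x'=t'$.
So the first term is disjoint from $X \times \Omega$ and contributes 0.
The variety $\Delta \times e=\{((x,x),(o,x'))\}$ meets the locus $t=t'$ transversally along $x=o$.
So the second term contributes $[X^o]$.
The third term is $j_*[o \times \Omega]$.
The normal bundle of $j$ restricts to $\lambda^{\oplus n}$ on $o \times \Omega$.
By the self-intersection formula, this term contributes $c_1(\lambda)^n$.
\end{proof}

\begin{lem}\label{lem:sq-R}
Under \eqref{eq:assume}, we have $\varphi(\sq(\Gamma))=0$ for all $\Gamma \in R$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:sq}, we may assume that $\Gamma=(1 \times f)_*\Gamma'$ as cycles.
Here $W=\coprod_i W_i$ is a finite disjoint union of smooth projective rational varieties,
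$f:W \to X$ is a morphism, and $\Gamma'$ is an $n$-cycle on $X \times W$.
Let $\Omega_W$ and $Q_W$ be the quotients, by the exchange of the factors,
of the open subsets of $W^2$ and $(X \times W)^2$ defined by $f(w) \ne f(w')$.
The natural maps $\Omega_W \to \Omega$ and $Q_W \to Q$ are proper, and
the inverse image of $X \times \Omega$ in $Q_W$ is $X \times \Omega_W$.
The cycle $\Gamma' \times \Gamma'$ descends to a cycle on $Q_W$, whose push-forward is $\Gamma^{(2)}$.
Since refined Gysin maps commute with proper push-forward \cite[Thm. 6.2]{F},
$\sq(\Gamma)$ lies in the image of $\Ch_n(\Omega_W) \to \Ch_n(\Omega)$.

Suppose that $\varphi(\sq(\Gamma)) \ne 0$.
Let $V \subset \Omega_W$ be the inverse image of $\Omega \cap M$.
Then the generic fiber of the composite $V \to \Omega \cap M \xrightarrow{\rho} X$
has a closed point of odd degree.
Each connected component of $V$ is smooth, and it is open in
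$W_i \times W_{i'}$ or in $\Sym^2 W_i$ for some $i,i'$.
These varieties are rational, since $\Sym^2 \PP^m$ $(m \geq 1)$ is birational to a projective bundle over
the Grassmannian of lines.
Hence $\eta$ is liftable over an extension of odd degree, which contradicts \eqref{eq:assume}.
\end{proof}

\subsection{Parametrizations of odd degree.}

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex cubic hypersurface of dimension $n \geq 3$.
The following conditions are equivalent.
\begin{enumerate}
\item[(1)]
There is a dominant rational map $\PP^n \dashrightarrow X$ of odd degree.
\item[(2)]
$\CH_0(X)$ is universally trivial.
\item[(3)]
$\eta=o$ in $\CH_0(X_K)/2$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication (1) $\Rightarrow$ (2) is the well-known fact recalled in the introduction (see \cite{V}),
and (2) $\Rightarrow$ (3) is obvious.

Assume (3). By Proposition \ref{prop:cut} with $p=2$, it is enough to show that \eqref{eq:assume} is false.
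Suppose that it holds.
By Proposition \ref{prop:diagonal}, $\Gamma:=\Delta+\epsilon\,[o \times X] \in R$ for some $\epsilon \in \{0,1\}$.
By \eqref{eq:assume}, every class in $R$ has even degree over the second factor of $X \times X$.
This degree is $1+\epsilon$ for $\Gamma$, so $\epsilon=1$.
Then Lemma \ref{lem:sq-diagonal} and Lemma \ref{lem:values} give
$$
\varphi(\sq(\Gamma))=\varphi([X^o])+\varphi(c_1(\lambda)^n)=1.
$$
This contradicts Lemma \ref{lem:sq-R}. Therefore (1) holds.
\end{proof}

\section{Examples}\label{sect:example}

\subsection{The case where $n=3$.}

Let $X$ be a smooth cubic threefold and $(J(X),\theta)$ its intermediate Jacobian.
Voisin \cite{V} proved that $\CH_0(X)$ is universally trivial if and only if
$\theta^4/4! \in H^8(J(X),\ZZ)$ is the class of an algebraic 1-cycle with integral coefficients.
She also proved that this holds on a non-empty countable union of subvarieties of codimension at most 3
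in the 10-dimensional moduli space. By Theorem \ref{thm:main}, we get the following.

\begin{cor}\label{cor:threefold}
A smooth complex cubic threefold $X$ has a unirational parametrization of odd degree
if and only if $\theta^4/4!$ is algebraic.
The locus of such cubics contains subvarieties of dimension at least $7$ of the moduli space.
\end{cor}

All these threefolds are irrational by \cite{CG}.

\begin{ex}
Assume that $J(X)$ is isomorphic, as an unpolarized abelian variety, to a product of Jacobians of curves.
By Beckmann and de Gaay Fortman \cite{BG}, the integral Hodge conjecture for 1-cycles holds on such a product.
Hence $X$ has a parametrization of odd degree.
This applies to the Klein cubic
$$
x_0^2x_1+x_1^2x_2+x_2^2x_3+x_3^2x_4+x_4^2x_0=0,
$$
whose intermediate Jacobian is isomorphic to a product of elliptic curves \cite{R}.
\end{ex}

\subsection{The case where $n \geq 4$.}

\begin{ex}
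The group $\CH_0(X)$ is universally trivial in the following cases.
\begin{enumerate}
\item[(1)]
$X$ is a special cubic fourfold whose discriminant is not divisible by 4 \cite[Thm. 5.6]{V}.
\item[(2)]
$F$ is a sum of forms in disjoint sets of at most three variables \cite[Thm. 3.8]{CT}.
\end{enumerate}
So Theorem \ref{thm:main} gives a common proof of the existence statements in \cite{Odd} for (1),
and in \cite{YYZ} for (2) with $n$ odd.
\end{ex}

\begin{rem}
Assume that $n$ is odd or $n=4$.
By \cite[Thm. 1.1]{V}, $\CH_0(X)$ is universally trivial as soon as $\Delta-[X \times o]$ has the same class in
$H^{2n}(X \times X,\ZZ)$ as a cycle supported on $D \times X$ for a divisor $D \subset X$.
Hence in these dimensions, this cohomological condition is also equivalent to the existence of
a parametrization of odd degree.
\end{rem}

\subsection{Specialization.}

\begin{cor}\label{cor:special}
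Let $\mathcal X \to T$ be a family of smooth cubic hypersurfaces of dimension $n \geq 3$ over a complex variety.
The set of $t \in T(\CC)$ such that $\mathcal X_t$ has a unirational parametrization of odd degree
is a countable union of Zariski closed subsets.
If a very general fiber has such a parametrization, then so does every fiber.
\end{cor}

\begin{proof}
In a smooth projective family, the fibers with universally trivial $\CH_0$ are parameterized by
a countable union of Zariski closed subsets (see \cite[sect. 2]{CP}).
So the first claim follows from Theorem \ref{thm:main}.
Since $T(\CC)$ is not a countable union of proper closed subsets, the second claim follows from the first.
\end{proof}

\end{document}
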